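\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Real}{\mathbb R}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\title[The asymptotic Plateau problem in $\CH^{n+1}$]{The asymptotic Plateau problem and minimal Lagrangians in complex hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the asymptotic Plateau problem for integral currents in complex hyperbolic space, in every dimension and codimension, and prove that the solutions are regular up to the ideal boundary wherever that boundary is horizontal or transverse to the contact distribution. For Legendrian boundaries in complex dimension at least three, the optimal H\"older exponent is irrational, and a solution exceeds it exactly when it is Lagrangian. As an application, every connected Legendrian of nearly least $CR$-volume bounds a minimal Lagrangian ball.
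\end{abstract}
\maketitle

\section{Introduction}

In \cite{BB}, Bernstein and Bhattacharya showed that the Colding-Minicozzi entropy of a minimal submanifold of $\CH^{n+1}$ is determined by the $CR$-volume of its ideal boundary, provided this boundary is horizontal and the submanifold is $C^2$ up to it. They asked whether submanifolds with this regularity can be produced by minimizing area, particularly in high codimension. They also noted that few minimal Lagrangian submanifolds of $\CH^{n+1}$ are known. In this article we answer their question affirmatively for every smooth closed oriented horizontal boundary. We also find the optimal regularity in the Legendrian case and show that it detects the Lagrangian condition.

We normalize the sectional curvatures of $X=\CH^{n+1}$ to lie in $[-4,-1]$. The \emph{Bergman compactification} of $X$ is the closed unit ball of $\mathbb C^{n+1}$. The \emph{modified Bergman compactification} of \cite{BB} is the same ball, with $\sqrt{1-|\mathbf z|^2}$ declared to be a smooth boundary defining function. As in \cite{BB}, a submanifold is \emph{weakly $C^{k,\alpha}$-asymptotically regular} if its closure in the modified compactification is, near $\partial_\infty X$, a $C^{k,\alpha}$ submanifold with boundary that is transverse to $\partial_\infty X$.

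Throughout, $2\leq m\leq 2n+1$ and $\Gamma\subset\partial_\infty X=\mathbb S^{2n+1}$ is a smooth, closed, oriented, embedded submanifold of dimension $m-1$. Let $\mathcal H$ be the contact distribution of $\mathbb S^{2n+1}$. We call $p\in\Gamma$ \emph{transverse} if $T_p\Gamma\not\subset\mathcal H_p$, and \emph{horizontal} if $\Gamma$ is tangent to $\mathcal H$ on a neighborhood of $p$. Points of these two types form an open dense subset of $\Gamma$.

\begin{definition}\label{SpanDef}
A locally integral $m$-current $T$ in $X$ with $\partial T=0$ \emph{spans} $\Gamma$ if $\spt T$ accumulates at infinity only on $\Gamma$, and
$$
T(d\psi)=\int_\Gamma\psi
$$
for every smooth $(m-1)$-form $\psi$ on the Bergman compactification that is closed near $\Gamma$.
\end{definition}

This condition is purely homological and imposes no bound on the growth of the mass. Our first result is the following.

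\begin{thm}\label{main1}
There is an area-minimizing current that spans $\Gamma$. If $T$ is any such current and $p\in\Gamma$ is horizontal or transverse, then near $p$ the current $T$ is a smooth submanifold with multiplicity one. Its closure is, near $p$, a submanifold with boundary $\Gamma$ that is transverse to $\partial_\infty X$ and of class:
\begin{enumerate}
\item $C^{m,\alpha}$ for all $\alpha<1$ in the modified Bergman compactification, if $p$ is horizontal;
\item $C^{k,\alpha}$ for all $k+\alpha<1+\frac m2$ in the Bergman compactification, if $p$ is transverse.
\end{enumerate}
\end{thm}

In particular, if $\Gamma$ is horizontal, then $T$ has compact singular set and is weakly $C^2$-asymptotically regular, which is the hypothesis needed in \cite{BB}.

Suppose now that $\Gamma$ is \emph{Legendrian}, that is, horizontal with $m=n+1$. Set
$$
\alpha_m=\frac{\sqrt{(m+1)^2+16}-(m+1)}{2}.
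$$
For $m\geq3$ this is an irrational number in $(0,1)$. For instance, $\alpha_3=2\sqrt2-2$.

\begin{thm}\label{main2}
Let $m=n+1\geq3$ and let $\Gamma$ be Legendrian. Let $\Sigma$ be either the regular part of an area-minimizing current spanning $\Gamma$, or a weakly $C^2$-asymptotically regular minimal submanifold with ideal boundary $\Gamma$. Then $\Sigma$ is weakly $C^{m+1,\alpha}$-asymptotically regular for all $\alpha<\alpha_m$, and the following are equivalent:
\begin{enumerate}
\item $\Sigma$ is Lagrangian;
\item $\Sigma$ is weakly $C^{m+1,\alpha}$-asymptotically regular for all $\alpha<1$;
\item $\Sigma$ is weakly $C^{m+1,\alpha}$-asymptotically regular for some $\alpha>\alpha_m$.
\end{enumerate}
Moreover, for every $m\geq3$ there is a Legendrian sphere that is spanned by no Lagrangian area-minimizing current. Hence the exponent $\alpha_m$ is optimal.
\end{thm}

\begin{rem}
Thus, for $m\geq3$, a minimal submanifold that is smooth up to a Legendrian boundary is automatically Lagrangian. In real hyperbolic space, by contrast, minimizers of even dimension are always smooth up to a smooth boundary \cite{JX1,JX2}. The exponent comes from the Jacobi operator of $\mathbb H^m\subset\CH^m$, which is, up to sign, the Hodge Laplacian on one-forms plus $2(m+1)$. Its decaying closed solutions are Lagrangian deformations and have rate $m+1$. The coclosed ones have rate $m+\alpha_m$.
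\end{rem}

The \emph{$CR$-volume}, $\lambda_{CR}[\Gamma]$, of a horizontal $\Gamma$ is the supremum of the volumes of its images under the $CR$-automorphisms of $\mathbb S^{2n+1}$. It is at least $|\mathbb S^{m-1}|$, with equality for totally geodesic spheres \cite{BB2}. Theorem \ref{main1} leads to the following existence result.

\begin{thm}\label{main3}
For each $n\geq1$ there is an $\eps>0$ with the following property. If $\Gamma$ is a connected Legendrian with $\lambda_{CR}[\Gamma]<(1+\eps)|\mathbb S^n|$, then $\Gamma$ is the ideal boundary of a smooth, embedded, area-minimizing Lagrangian submanifold diffeomorphic to $\Real^{n+1}$. It is the only properly embedded minimal $(n+1)$-dimensional submanifold with this ideal boundary.
\end{thm}

This gives an infinite-dimensional family of complete minimal Lagrangians in every dimension -- see Remark \ref{OpenRem}, and compare the symmetric examples of \cite{CMU}.

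We conclude by discussing earlier work. In real hyperbolic space, existence is due to Anderson \cite{Anderson}. Boundary regularity was proved by Hardt and Lin \cite{HardtLin} for hypersurfaces, and by Lin \cite{Lin} for chains modulo two in higher codimension. The case of integral currents was completed recently by Jiang and Xie \cite{JX1,JX2}; see also Wood \cite{Wood} for existence in conformally compact manifolds. Complex hyperbolic space is not conformally compact. Bangert and Lang \cite{BangertLang,Lang} constructed minimizers with prescribed limit set in a class of spaces that includes it, but we know of no previous boundary regularity theorem there.

Several of our ingredients come from elsewhere. The doubling estimate in Proposition \ref{ConvProp} adapts an idea of Colding and Minicozzi \cite{CM}, and its combination with Lin's comparison argument follows \cite{JX2}. The formal expansions are analogous to those of Graham and Witten \cite{GW}. Lemma \ref{SigmaLem} is a stationary version of a computation of Smoczyk \cite{Smoczyk}, and Proposition \ref{UCProp} is modeled on Mazzeo's unique continuation theorem \cite{Mazzeo}. The uniqueness in Theorem \ref{main3} uses a theorem of Bronstein \cite{Bronstein}.

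We do not prove regularity at points of $\Gamma$ that are neither horizontal nor transverse. At such points the blow-up of $\Gamma$ need not be a subgroup of the Heisenberg group, and the question remains open.

\section{Geometric background}

We fix coordinates adapted to a point at infinity and describe the submanifolds that arise as blow-ups. Our references for geometric measure theory are \cite{Federer,Simon}. An $m$-plane $P$ is identified with the orthogonal projection onto it, and $\Delta_Pf$ is the trace over $P$ of $\nabla^2f$. On tensors, $\Delta=\operatorname{tr}\nabla^2$.

\subsection{The half-space model}
Let $\langle\cdot,\cdot\rangle$ be the real inner product of $\mathbb C^n$ and let $\omega_0(a,a')=\langle ia,a'\rangle$. The Heisenberg group is $N=\mathbb C^n\times\Real$, with product, contact form and dilations
\begin{gather*}
(z,u)(z',u')=(z+z',u+u'-\omega_0(z,z')),\\
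\theta=du+\omega_0(z,dz),\qquad \delta_t(z,u)=(tz,t^2u).
\end{gather*}
Set $\|(z,u)\|=(|z|^4+4u^2)^{1/4}$, and let $d_N(p,q)=\|p^{-1}q\|$ be the associated distance. After choosing an ideal point $\infty\notin\Gamma$, we may write
$$
X=(0,\infty)_x\times N,\qquad g=\frac{dx^2+|dz|^2}{x^2}+\frac{\theta^2}{x^4},\qquad\Gamma\subset N,\qquad \mathcal H=\ker\theta.
$$
Indeed, with $W=x^2+|z|^2-2iu$, the Cayley transform $\mathbf z=(2z,1-W)/(1+W)$ is an isometry onto the Bergman ball, and
\begin{equation}\label{CayleyEqn}
1-|\mathbf z|^2=\frac{4x^2}{|1+W|^2}.
\end{equation}
Away from $\infty$, it follows that $(x^2,z,u)$ are coordinates on the Bergman compactification and $(x,z,u)$ are coordinates on the modified one.

The isometries $I_{t,p}(x,q)=(tx,p\,\delta_tq)$ are the left translations of a group structure on $X$ with identity $o=(1,0)$. The left-invariant fields
$$
e_0=x\partial_x,\qquad e_a=x(\partial_a-\omega_0(z,a)\partial_u)\quad(a\in\mathbb C^n),\qquad e_*=x^2\partial_u
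$$
are dual to the orthonormal coframe $e^0=dx/x$, $e^z=dz/x$, $e^*=\theta/x^2$. The complex structure is given by $Je_a=e_{ia}$ and $Je_*=e_0$, and we write $\omega=g(J\cdot,\cdot)$. These fields are parallel along $e_0$, and
\begin{equation}\label{ConnEqn}
\begin{gathered}
\nabla_{e_a}e_{a'}=\langle a,a'\rangle e_0-\omega_0(a,a')e_*,\qquad\nabla_{e_a}e_*=\nabla_{e_*}e_a=e_{ia},\\
\nabla_{e_a}e_0=-e_a,\qquad\nabla_{e_*}e_0=-2e_*,\qquad\nabla_{e_*}e_*=2e_0.
\end{gathered}
\end{equation}
In particular, $b=-\log x$ satisfies $\Delta_Pb\geq m-1$. We also use the proper function
$$
\Psi=x^{-4}+x^4+|z|^4+u^2\geq2.
$$
The frame preserves weighted homogeneous polynomials of degree four, so $\log\Psi$ has bounded gradient and Hessian.

Let $\rho$ be the distance to a point. Then $\nabla^2\rho=\coth\rho\,(g-d\rho^2)+\tanh\rho\,(d\rho\circ J)^2$. Hence the field $Y_\vartheta=\vartheta(\rho)\sinh^{1-m}\rho\,\nabla\rho$ satisfies
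\begin{equation}\label{MonoEqn}
\sinh^{m-1}\rho\,\Div_PY_\vartheta=\vartheta'|P\nabla\rho|^2+m\vartheta\coth\rho\,(1-|P\nabla\rho|^2)+\vartheta\tanh\rho\,|PJ\nabla\rho|^2.
\end{equation}
Let $\mathcal V(r)=\int_0^r\sinh^{m-1}$. Since $m\mathcal V\coth\rho>\sinh^{m-1}\rho$, we have $\Div_PY_{\mathcal V}\geq1$, with equality only if $\nabla\rho\in P$ and $J\nabla\rho\perp P$.

\subsection{Model submanifolds}
A \emph{model} is an $(m-1)$-dimensional subgroup $G\subset N$ of one of two kinds:
\begin{itemize}
\item \emph{horizontal}: $G=V\times\set0$, where $V\subset\mathbb C^n$ is an isotropic real subspace;
\item \emph{vertical}: $G=V\times\Real$, where $V\subset\mathbb C^n$ is any real subspace.
\end{itemize}
A horizontal model with $m=n+1$ is called \emph{Legendrian}. Let $G^\perp$ be the Euclidean orthogonal complement of $G$. Each point of $N$ is uniquely a product $q\xi$ with $q\in G$ and $\xi=(\xi',\xi'')\in G^\perp\subset\mathbb C^n\times\Real$.

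The subgroup $S=S_G=(0,\infty)\times G$ of $X$ is minimal by \eqref{ConnEqn}. In the horizontal case it is a totally geodesic, isotropic copy of $\mathbb H^m$. In the vertical case it need not be totally geodesic. The next two lemmas are proved in Appendix \ref{CompApp}.

\begin{lem}\label{BarrierLem}
The smooth function $f_G=\sinh^2\dist(\cdot,S)$ satisfies $\Delta_Pf_G\geq2f_G$ for every $m$-plane $P$.
\end{lem}

We use the left-invariant frame to identify normal fields on $S$ with functions $v:S\to G^\perp$. Let $L$ be the Jacobi operator of $S$. Set $\nu=m-1$ in the horizontal case and $\nu=m$ in the vertical case, so that $\Delta_Sx^k=k(k-\nu)x^k$.

\begin{lem}\label{JacobiLem}
If $Lv=0$, then $\Delta_S|v|\geq c|v|$ wherever $v\neq0$. Here $c=m+3$ for a Legendrian model and $c=m$ otherwise. On functions of $x$ alone,
$$
L=(x\partial_x)^2-\nu\,x\partial_x-E.
$$
In the vertical case $E=m+1$. In the horizontal case $E$ acts by $m$, $m+4$ and $2m+2$ on $(V+iV)^\perp$, $iV$ and $\Real e_*$, respectively.
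\end{lem}

An \emph{indicial root} is a number $k$ such that $k(k-\nu)$ is an eigenvalue of $E$. The non-negative roots belonging to the three summands of the horizontal case are $m$, $m+\alpha_m$ and $m+1$. The first summand is absent for a Legendrian model. Let $\gamma$ be the least non-negative root and let $\kappa=\lceil\gamma\rceil$. Thus
\begin{equation}\label{RootEqn}
(\gamma,\kappa)=\begin{cases}(m,\,m)&G\text{ horizontal, not Legendrian},\\(m+\alpha_m,\,m+1)&G\text{ Legendrian},\\(m+1,\,m+1)&G\text{ vertical}.\end{cases}
\end{equation}

\subsection{Blow-ups of the boundary}
Let $\Gamma_j\subset N$ be closed oriented submanifolds and let $G$ be an oriented model. We write $\Gamma_j\to G$ if there are orientation preserving diffeomorphisms $\iota_j$, from open sets exhausting $G$ onto open subsets of $\Gamma_j$, with two properties:
\begin{itemize}
\item the $\iota_j$ converge locally uniformly to the inclusion of $G$;
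\item for each compact $K\subset N$ there is a compact $K'\subset G$ with $\Gamma_j\cap K\subset\iota_j(K')$ for all large $j$.
\end{itemize}
The convergence is \emph{smooth} if the $\iota_j$ converge in $C^\infty_{loc}$.

Give $\Gamma$ the metric induced by $|dz|^2+\theta^2$, and let $\beta(p)\leq1$ be the norm of $\theta$ on $T_p\Gamma$. Let $V_p=dz(T_p\Gamma\cap\ker\theta)$. Put $G_p=V_p\times\Real$ if $p$ is transverse and $G_p=V_p\times\set0$ if $p$ is horizontal. Finally, set $\Gamma_{t,p}=\delta_{1/t}(p^{-1}\Gamma)$.

\begin{lem}\label{BlowupLem}
Let $t_j\to0$ and $p_j\in\Gamma$. Suppose that $\beta(p_j)/t_j\to\infty$, or that $p_j$ converges to a horizontal point. Then a subsequence of $\Gamma_{t_j,p_j}$ converges smoothly to a model. If $p_j$ converges to a horizontal or transverse point $p$, then this model is $G_p$.
\end{lem}
\begin{proof}
For $p\in\Gamma$, parameterize $p^{-1}\Gamma$ near $0$ by $s=(s_1,s')\in\Real^{m-1}$, with bounds uniform in $p$, so that the coordinate vectors are orthonormal at $0$ and
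\begin{equation}\label{TaylorEqn}
z=\ell_p(s)+O(|s|^2),\qquad u=\beta(p)s_1+Q_p(s)+O(|s|^3).
\end{equation}
Here $\ell_p$ is linear and $Q_p$ is quadratic. As $\Gamma$ is compact and embedded, the points of $p^{-1}\Gamma$ with gauge $O(t)$ have $|s|=O(t)$, and so $\beta(p)|s_1|=O(t^2)$.

In the first case, substitute $s=(t_j^2\bar s_1/\beta(p_j),t_j\bar s')$. A subsequence of the rescaled parameterizations converges smoothly to $\bar s\mapsto(\ell(0,\bar s'),\bar s_1+Q(0,\bar s'))$, which is a diffeomorphism onto a vertical model. In the second case $\theta$ and $d\theta$ vanish on $\Gamma$ near $p_j$. Hence the image of $\ell_{p_j}$ is isotropic and $u=O(|s|^3)$, and we substitute $s=t_j\bar s$.
\end{proof}

\section{Existence and convergence of minimizers}

For $h\geq0$, let $\mathcal C_h=(h,\infty)\times\Gamma$, oriented so that its boundary is $\set h\times\Gamma$. An area-minimizing current $T$ is a \emph{minimizer for $(\Gamma,h)$} if either $h=0$ and $T$ spans $\Gamma$, or $h>0$ and $T$ is compactly supported with $\partial T=\set h\times\Gamma$. The isometry $I_{t,p}^{-1}$ takes $T$ to a minimizer for $(\Gamma_{t,p},h/t)$. We use three elementary properties of such currents.
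\begin{enumerate}
\item[(M1)] For compactly supported $Y$, $\left|\int\Div_TY\,d\|T\|\right|\leq\int|Y|\,d\|\partial T\|$. To see this, compare $T$ with its image under the flow of $\pm Y$, together with the surface swept out by $\partial T$.
\item[(M2)] If $y\in\spt T\setminus\spt\partial T$ and $\Delta_Pf>0$ for all $m$-planes $P$ at $y$, then $f|_{\spt T}$ has no local maximum at $y$. Otherwise, perturb $f$ to make the maximum strict and apply (M1) near $y$ to $(f-c)_+^2\nabla f$, with $c$ slightly less than $f(y)$.
\item[(M3)] If $\phi$ is a smooth closed $m$-form on the Bergman compactification that vanishes near $\Gamma\cup\set\infty$, then $T(\phi)=\mathcal C_h(\phi)$. Indeed, $\phi=d\psi$ and both sides equal $\int_{\set h\times\Gamma}\psi$.
\end{enumerate}

\subsection{Convergence to the models}
We first locate the support of a minimizer up to bounded distance.

\begin{lem}\label{HullLem}
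There is an $R_0=R_0(n)$ such that $d_N(q,\Gamma)\leq R_0x$ for every point $(x,q)$ in the support of a minimizer for $(\Gamma,h)$. For fixed $\Gamma$, the function $x$ is bounded above on these supports, uniformly for $h\leq1$.
\end{lem}
\begin{proof}
After applying an isometry we may assume $q=0$ and $d_N(0,\Gamma)=1$. Fix a smooth $\varphi:N\to[0,1]$ that is supported in $\set{\|\cdot\|<1}$ and equals one near $0$. By \eqref{ConnEqn}, $|\nabla^2\varphi|\leq Cx$ on $\set{x\leq1}$, while
$$
\Delta_P\sqrt x=\sqrt x\left(\tfrac14|P\nabla b|^2-\tfrac12\Delta_Pb\right)\leq-\tfrac14\sqrt x.
$$
Hence, for $R_0$ large, $f=\varphi-\sqrt{R_0x}$ satisfies $\Delta_Pf>0$ wherever $f>0$. The closure of $\set{f>0}$ misses $[0,\infty)\times\Gamma$. So a positive supremum of $f$ on $\spt T$ would be attained away from $\spt\partial T$, contradicting (M2). Thus $f(x,0)\leq0$, which is the first claim.

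For the second, move $f$ by an isometry so that $\set{f>0}$ is a neighborhood of $\infty$ whose closure misses $[0,1]\times\Gamma$, and argue in the same way.
\end{proof}

\begin{prop}\label{ConvProp}
Suppose that $\Gamma_j\to G$ and that $T_j$ is a minimizer for $(\Gamma_j,h_j)$.
\begin{enumerate}
\item If $\Gamma_j\to G$ smoothly, then $\sup_j\|T_j\|(K)<\infty$ for each compact $K\subset X$.
\item If all $h_j=0$, then $T_j\to S_G$ smoothly, with multiplicity one, on compact subsets of $X$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: Confinement.} We claim that $f_G\to0$ uniformly on $K\cap\spt T_j$ for each compact $K\subset X$. By Lemma \ref{HullLem}, for large $j$ the points $(x,q)$ of this set satisfy $d_N(q,G)\leq(R_0+1)x$. As $f_G$ is invariant under the group $S$, they satisfy $f_G\leq C_0$, where $C_0$ does not depend on $K$.

Fix $\eps>0$ and let $K_\eps=\set{\eps\log\Psi\leq C_0+1}$. For large $j$, the function $f_G-\eps\log\Psi$ is negative on $\partial K_\eps\cap\spt T_j$. Suppose its maximum on $K_\eps\cap\spt T_j$ is positive. If the maximum is attained on $\spt\partial T_j$, then $f_G=o(1)$ at that point. Otherwise $f_G\leq C\eps$ there, by (M2) and Lemma \ref{BarrierLem}. In all cases,
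$$
f_G\leq C\eps+\eps\log\Psi+o(1)\quad\text{on }K_\eps\cap\spt T_j.
$$
The claim follows by letting $j\to\infty$ and then $\eps\to0$.

\emph{Step 2: Projection.} Define a retraction $\Pi:X\to S$ by
$$
\Pi(x,q\xi)=\left(\left((x^2+|\xi'|^2)^2+|\xi''|^2\right)^{1/4},q\right),\qquad q\in G,\ \xi\in G^\perp.
$$
It extends to a proper map on $([0,\infty)\times N)\setminus(\set0\times G)$ that is smooth in $(x^2,z,u)$. For $r\leq\frac34$, let $\Omega_r\subset S$ be the Euclidean ball of radius $r$ about $o$. Set $Z_r=\Pi^{-1}(\Omega_r)$ and $M_j(r)=\|T_j\|(Z_r)$. We consider only large $j$.

The closure of $Z_{3/4}$ meets $\set{x=0}$ in a compact set disjoint from $G$. By Lemma \ref{HullLem}, $\spt T_j\cap\overline{Z}_{3/4}$ therefore lies in a fixed compact subset of $X$. By Step 1, it lies within distance $\eps_j\to0$ of $S$. Applying (M3) to the pullbacks of $m$-forms with compact support in $\Omega_r$ gives
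\begin{equation}\label{ProjEqn}
\Pi_\#(T_j\llcorner Z_r)=\Pi_\#\left(\left((h_j,\infty)\times\Gamma_j\right)\llcorner Z_r\right).
\end{equation}
Under the hypothesis of (1), this current has bounded mass and $\|\partial T_j\|(Z_{3/4})$ is bounded. Under the hypothesis of (2), it is $\Omega_r$ with multiplicity one, because the maps $(x,q)\mapsto\Pi(x,\iota_j(q))$ converge locally uniformly to the identity and so have degree one over $\Omega_r$.

\emph{Step 3: Doubling.} Let $f=|\Pi-o|^2-\Lambda f_G$, and consider $m$-planes $P$ at points of $\overline\Omega_{3/4}\setminus\Omega_{1/8}$. At these points $\nabla f_G=0$ and $f|_S$ is not critical. So $P\nabla f=0$ implies $P\neq TS$, and hence $\Delta_Pf_G>0$. By compactness we may choose $\Lambda$, and then $k\geq2$, so that
$$
k|P\nabla f|^2-\Delta_Pf\geq1
$$
for all $m$-planes over a neighborhood in $X$ of this annulus.

Let $\varphi(s)=(\frac12-s)_+^k$ and $Y=-\varphi(f)\nabla f$. On $\spt T_j\cap\overline Z_{3/4}$ we have $f=|\Pi-o|^2+o(1)$. In particular, $Y$ vanishes on $\spt T_j$ near $\partial Z_{3/4}$ and may be cut off there. Since $-\varphi'\geq k\varphi$ on $[-\frac12,\infty)$,
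$$
\Div_PY=-\varphi'(f)|P\nabla f|^2-\varphi(f)\Delta_Pf\geq\varphi(f)
$$
on $\spt T_j\cap Z_{3/4}\setminus Z_{1/4}$. Moreover, $\varphi(f)\geq4^{-k}$ on $Z_{1/2}$, and $\Div_PY$ is bounded on $\spt T_j\cap Z_{1/4}$. Hence (M1) gives
\begin{equation}\label{DoublingEqn}
M_j(\tfrac12)\leq C\left(M_j(\tfrac14)+1\right).
\end{equation}

\emph{Step 4: Comparison.} For almost every $r$, the current $\partial(T_j\llcorner Z_r)$ has mass at most $C(M_j'(r)+1)$. The geodesic homotopy from the identity to $\Pi$ moves its support by at most $C\eps_j$. The current swept out by this homotopy, together with \eqref{ProjEqn}, is a competitor for $T_j\llcorner Z_r$. Thus $M_j(r)\leq C+C\eps_jM_j'(r)$. Integrating over $(\frac14,\frac12)$ and using \eqref{DoublingEqn},
$$
M_j(\tfrac14)\leq C+C\eps_jM_j(\tfrac12)\leq C+C\eps_jM_j(\tfrac14).
$$
So $M_j(\frac14)$ is bounded. By homogeneity the same argument applies at every point of $S$. Together with Step 1, this bounds the masses on compact sets in both cases, and proves (1).

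In case (2), the compactness theorem for minimizers shows that any subsequence has a further subsequence converging, together with its mass measures, to a cycle supported in $S$. By \eqref{ProjEqn}, this cycle is $S$ with multiplicity one. Allard's regularity theorem then gives smooth convergence.
\end{proof}

\subsection{Existence}
If $\Gamma$ is not horizontal, then the cone over $\Gamma$ grows faster than $\mathbb H^m$, and the monotonicity argument of \cite{Anderson} does not bound the masses of approximating minimizers. We apply it only where $\Gamma$ is nearly horizontal, and use Proposition \ref{ConvProp} elsewhere.

\begin{prop}\label{ExistProp}
There is an area-minimizing current that spans $\Gamma$.
\end{prop}
\begin{proof}
Let $T_j$ be a minimizer for $(\Gamma,h_j)$, where $1\geq h_j\downarrow0$. It suffices to bound $\|T_j\|(B_r(o))$ for each $r$. Indeed, a subsequence then converges to an area-minimizing cycle, and Lemma \ref{HullLem} allows us to pass to the limit in $T_j(d\psi)=\int_{\set{h_j}\times\Gamma}\psi$ for $\psi$ as in Definition \ref{SpanDef}.

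Fix $R$ with $B_R(o)\supset[1,2]\times\set{\|q\|\leq2R_0+1}$. Lemma \ref{BlowupLem} and Proposition \ref{ConvProp}(1) show, by contradiction, that there is an $L_0$ with
\begin{equation}\label{GoodEqn}
\|T_j\|(B_R(t,p))\leq L_0\quad\text{whenever }p\in\Gamma\text{ and }\beta(p)\geq L_0t.
\end{equation}

Extend $\beta$ to $N$ as the norm of a smooth, compactly supported, vector valued function. Then $\beta$ is $C_1$-Lipschitz for $d_N$, for some $C_1$, and $|\nabla\beta|\leq Cx$ on $\spt T_j$. Choose $L_1\geq L_0+2C_1R_0$ so large that $\beta\leq L_1x$ on $B_r(o)$. Let $\chi=\chi_0(\beta/(L_1x))$, where $\chi_0$ is a cutoff equal to one on $[0,1]$ and zero on $[2,\infty)$. Then $|\nabla\chi|\leq C$ on $\spt T_j$.

Let $\vartheta$ be smooth, bounded, non-decreasing and equal to $\mathcal V$ on $[0,r]$, and center $Y_\vartheta$ at $o$. By \eqref{MonoEqn}, $\Div_PY_\vartheta$ is non-negative, and it is at least one on $B_r(o)$. Also $|Y_\vartheta|\leq Cx^{m-1}$, since $e^{-\rho}\leq x$. Applying (M1) to $\chi Y_\vartheta$ gives
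\begin{align*}
\|T_j\|(B_r(o))\leq{}& C\int_{\set{L_1x\leq\beta\leq2L_1x}}x^{m-1}\,d\|T_j\|\\
&+Ch_j^{m-1}\|\partial T_j\|(\set{\beta\leq2L_1h_j}).
\end{align*}
The volume element of $\set h\times\Gamma$ is at most $h^{1-m}(1+\beta/h)$ times that of $\Gamma$, so the second term is bounded.

For the first term, let $t$ be an integer power of two. If $(x,q)\in\spt T_j$ is in the domain of integration and $t\leq x<2t$, then by Lemma \ref{HullLem} $q$ is within $d_N$-distance $2R_0t$ of
$$
\Gamma^t=\set{p\in\Gamma:L_0t\leq\beta(p)\leq5L_1t}.
$$
Choose a maximal $ct$-separated subset $\set{p_i}$ of $\Gamma^t$ for the Riemannian metric of $\Gamma$. If $c>0$ is small, depending on $\Gamma$, $L_0$ and $L_1$, then by \eqref{TaylorEqn} the $ct$-ball about $p_i$ has $d_N$-radius at most $t$. It is also contained in $\tilde\Gamma^t=\set{p\in\Gamma:\frac12L_0t\leq\beta(p)\leq6L_1t}$. So there are at most $Ct^{1-m}|\tilde\Gamma^t|$ points $p_i$, and the balls $B_R(t,p_i)$ cover the part of $\spt T_j$ under consideration. By \eqref{GoodEqn}, the first term is at most $C\sum_t|\tilde\Gamma^t|$. This sum is finite because the sets $\tilde\Gamma^t$ have bounded overlap.
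\end{proof}

\section{Asymptotic behavior of minimal submanifolds}

In this section we prove Theorem \ref{main1}. Let $U\subset\Gamma$ be an open set consisting only of horizontal points or only of transverse points.

\subsection{Graphs near infinity}
Given $w(x,p)=(w',w'')\in G_p^\perp$ on $(0,x_0)\times U$, its \emph{graph} is the map
$$
F_w(x,p)=I_{x,p}(1,w(x,p))=(x,p\,\xi(x,p)),\qquad\xi=\delta_xw.
$$
Let $Y_i$ be a local orthonormal frame of $T\Gamma\cap\ker\theta$. In the transverse case, let $Y_*$ be tangent to $\Gamma$ with $\theta(Y_*)=1$. We write $D$ for any of the fields
$$
x\partial_x,\qquad xY_i,\qquad x^2Y_*.
$$
They act on the components of $w$ in a local orthonormal frame of $G_p^\perp$. The graph is \emph{tame} if $D^kw\to0$ as $x\to0$ for every $k\geq0$. Limits and $O$-estimates are understood to be locally uniform on $U$.

\begin{lem}\label{TameLem}
Near a horizontal or transverse point, an area-minimizing current that spans $\Gamma$ is a tame graph with multiplicity one. So is a weakly $C^2$-asymptotically regular minimal submanifold with horizontal ideal boundary $\Gamma$.
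\end{lem}
\begin{proof}
The map $(p,\xi)\mapsto p\xi$, with $\xi\in G_p^\perp$, is a tubular neighborhood map for $U$. So $(x,p,w)$ are coordinates on $X$ near the given point. Let $t_j\to0$ and $p_j\to p\in U$. By Lemma \ref{BlowupLem}, after applying $I_{t_j,p_j}^{-1}$ these coordinates converge smoothly to the corresponding global coordinates for $G_p$. The fields $D$ converge to a left-invariant orthonormal frame of $S_{G_p}$. By Lemma \ref{HullLem}, each point of the support near infinity lies at bounded distance from a point $(t,p)$ of $\mathcal C_0$ with $t$ small. The first claim now follows from Proposition \ref{ConvProp}(2).

In the second case the submanifold is a graph with $\xi$ of class $C^2$ up to $x=0$. Lemma \ref{HullLem} and Step 1 of Proposition \ref{ConvProp} use only (M2), so they still show that $w\to0$. That is, $\xi'=o(x)$ and $\xi''=o(x^2)$. Hence the first derivatives of $\xi'$, and the first and second derivatives of $\xi''$, vanish at $x=0$. It follows that $Dw,D^2w\to0$, and elliptic regularity gives the higher derivatives.
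\end{proof}

Let $\mathbf H$ be the mean curvature of $F_w$, and define $\mathcal M(w)\in G_p^\perp$ by
$$
\langle\mathcal M(w),\dot w\rangle=g\left(\mathbf H,\partial_sF_{w+s\dot w}|_{s=0}\right).
$$
Let $\sigma(w)$ denote the components of $F_w^*\omega$ in the frame $D$. Writing $e^0,e^z,e^*$ also for the restrictions of these forms to $\mathcal C_0$, the group law gives
\begin{equation}\label{CoframeEqn}
\begin{gathered}
F_w^*e^0=e^0,\qquad F_w^*e^z=e^z+dw'+w'e^0,\\
F_w^*e^*=e^*+dw''+2w''e^0+2\omega_0(w',e^z)+\omega_0(w',dw').
\end{gathered}
\end{equation}
The functions $e^0(D)$, $e^z(D)$ and $e^*(D)$ are smooth across $x=0$, and at $(0,p)$ they agree with those of the model $G_p$. Applying any $D$ to a smooth function of $(x,p)$ gives $O(x)$, and the connection coefficients \eqref{ConnEqn} are constant. Therefore
\begin{equation}\label{StructEqn}
\mathcal M(w)=\Phi(x,p,w,Dw,D^2w),
\end{equation}
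where $\Phi$ is smooth for $(x,w,Dw)$ near zero, including $x\leq0$, and $\Phi(0,p,\cdot)$ is the corresponding operator for $G_p$. In particular, $\Phi(0,p,0)=0$ and the linearization there is the Jacobi operator $L$. In the same way, $\sigma(w)$ is a smooth function of $(x,p,w,Dw)$ that agrees at $x=0$ with that of the model.

\begin{lem}\label{FormalLem}
There is a unique $\hat w=\sum_{k=1}^{\kappa-1}x^kw_k(p)$, with smooth coefficients, such that $\mathcal M(\hat w)=O(x^\kappa)$. In the transverse case $\hat w$ is odd in $x$.
\end{lem}
\begin{proof}
We have $\mathcal M(0)=O(x)$. If $w=O(x)$ is smooth and $k\geq1$, then \eqref{StructEqn} and Lemma \ref{JacobiLem} give
$$
\mathcal M(w+x^kw_k)=\mathcal M(w)+x^k\left(k(k-\nu)-E\right)w_k+O(x^{k+1}).
$$
By \eqref{RootEqn}, none of $1,\ldots,\kappa-1$ is an indicial root, so the $w_k$ are determined inductively. The reflection $x\mapsto-x$ preserves $g$. In the transverse case it takes the graph of $\hat w$ to the graph of $-\hat w(-x,p)$, so uniqueness shows that $\hat w$ is odd.
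\end{proof}

\subsection{Rate of decay}
We compare a minimal graph with $\hat w$ by blowing up. This requires a Liouville theorem on the models.

\begin{lem}\label{LiouvilleLem}
There is an $\eps_0=\eps_0(n)>0$ with the following property. If $Lv=0$ on $S_G$ and $|v|\leq Cx^\mu\Psi^{\eps_0}$ for some $\mu\in[0,\kappa]$, then $v$ depends only on $x$.
\end{lem}
\begin{proof}
Suppose first that $0\leq\mu\leq\kappa-1$. In each case of \eqref{RootEqn} we have $\mu(\mu-\nu)\leq c-1$, with $c$ as in Lemma \ref{JacobiLem}. So, for $\eps_0$ small, $B=x^\mu\Psi^{2\eps_0}$ satisfies $\Delta_SB<cB$. The ratio $|v|/B$ tends to zero at infinity, and by Lemma \ref{JacobiLem} it has no positive maximum. Hence $v=0$.

Now let $\kappa-1<\mu\leq\kappa$. Left translations by $G$ preserve $L$, and interior estimates bound the frame derivatives of $v$ by $Cx^\mu\Psi^{\eps_0}$. In the vertical case, $\partial_uv=x^{-2}e_*v$ is therefore a solution that satisfies the hypothesis with $\mu-2$ in place of $\mu$. It vanishes by the first paragraph. In both cases it now follows that, for $a\in V$, $\partial_av=x^{-1}e_av$ is a solution that satisfies the hypothesis with $\mu-1$. It vanishes as well.
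\end{proof}

Let $w$ be a tame minimal graph and set $v=w-\hat w$. Then
\begin{equation}\label{LinEqn}
\mathcal Lv=-\mathcal M(\hat w),\qquad\mathcal L=\int_0^1d\mathcal M_{\hat w+sv}\,ds.
\end{equation}
The right side is $O(x^\kappa)$, together with all its $D$-derivatives. Under the rescalings in the proof of Lemma \ref{TameLem}, the coefficients of $\mathcal L$ converge smoothly to those of $L$. In particular, by interior estimates,
\begin{equation}\label{DerivEqn}
v=O(x^\mu)\text{ with }\mu\leq\kappa\quad\Longrightarrow\quad D^kv=O(x^\mu)\text{ for all }k.
\end{equation}

\begin{lem}\label{ImproveLem}
Suppose that $v=O(x^\mu)$, where $\mu\geq0$. Let $0<\eps\leq\eps_0$ with $\mu+\eps\leq\kappa$. Then one of the following holds:
\begin{enumerate}
\item $v=O(x^{\mu+\eps})$.
\item There are $t_j\to0$, $p_j\to p\in U$ and $c_j>0$, with $t_j^{\mu+\eps}/c_j\to0$, such that $c_j^{-1}v\circ I_{t_j,p_j}$ converges smoothly on compact sets to a non-zero solution of $Lv_\infty=0$ on $S_{G_p}$. This limit is a sum of terms $x^kv_0$, where $v_0$ is constant and $k\in[\mu,\mu+\eps]$ is an indicial root.
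\end{enumerate}
\end{lem}
\begin{proof}
Let $K\subset U$ be compact, let $K'\subset U$ be a compact neighborhood of $K$, and fix a small $x_1>0$. For $\eta>0$ set
$$
\varpi_\eta=x^\mu\left(\eta+x+\dist(p,K)\right)^\eps,\qquad M_\eta=\sup_{(0,x_1]\times K'}\frac{|v|}{\varpi_\eta}<\infty.
$$
If $M_\eta$ stays bounded as $\eta\to0$ for every $K$, then (1) holds. Otherwise there are $K$, $\eta_j\to0$ with $M_{\eta_j}\to\infty$, and points $(t_j,p_j)$ at which $|v|\geq\frac12c_j$, where $c_j=M_{\eta_j}\varpi_{\eta_j}(t_j,p_j)$. Note that $t_j^{\mu+\eps}/c_j\leq1/M_{\eta_j}\to0$.

Since $|v|/\varpi_\eta\leq C(x+\dist(p,K))^{-\eps}$, we have $t_j\to0$ and, along a subsequence, $p_j\to p\in K$. The point of $\Gamma$ that corresponds to a fixed $(z,u)\in G_p$ is at distance at most $t_j(C|z|+o(1))$ from $p_j$. Hence, on compact subsets of $S_{G_p}$, the functions $v_j=c_j^{-1}v\circ I_{t_j,p_j}$ satisfy
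$$
|v_j|\leq x^\mu(1+x+C|z|+o(1))^\eps.
$$
The rescaled right side of \eqref{LinEqn} is $O(t_j^\kappa/c_j)$ and so tends to zero. Thus a subsequence converges smoothly to a solution $v_\infty$ with $|v_\infty(o)|\geq\frac12$. By Lemma \ref{LiouvilleLem}, $v_\infty$ depends only on $x$, and so it is a sum of terms $x^kv_0$. The bound $|v_\infty|\leq x^\mu(1+x)^\eps$ at $z=0$ forces $k\in[\mu,\mu+\eps]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Existence is Proposition \ref{ExistProp}. By Lemma \ref{TameLem}, near $p$ any solution is a tame minimal graph with multiplicity one. There is no indicial root in $[0,\gamma)$. So, starting from $\mu=0$, finitely many applications of Lemma \ref{ImproveLem} give
\begin{equation}\label{DecayEqn}
v=O(x^\mu)\quad\text{for every }\mu<\gamma.
\end{equation}
Let $\hat\xi=\delta_x\hat w$, which is smooth up to $x=0$ and vanishes there. By \eqref{DerivEqn}, $D^k(\xi-\hat\xi)=O(x^{\mu+1})$ for all $k$.

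In the horizontal case, the fields $D$ are $x$ times a smooth frame. Hence each coordinate derivative costs one power of $x$, and $\xi$ is of class $C^{k,\alpha}$ in $(x,p)$ for all $k+\alpha<\gamma+1$. As $\gamma\geq m$, this proves (1).

In the transverse case, $\hat\xi=x\hat w$ is a smooth function of $(x^2,p)$ by Lemma \ref{FormalLem}. Each derivative in these coordinates costs at most one power of $x^2$. Hence $\xi$ is of class $C^{k,\alpha}$ in $(x^2,p)$ for all $k+\alpha<\frac12(\gamma+1)=1+\frac m2$, which proves (2).
\end{proof}

\section{Legendrian boundaries and minimal Lagrangians}

In this section $m=n+1$ and $\Gamma$ is Legendrian, so that $\gamma=m+\alpha_m$ and $\kappa=m+1$. For an $m$-dimensional submanifold $\Sigma$, let $\mathbf A$ be its second fundamental form and let $\sigma=\omega|_\Sigma$. The following is proved in Appendix \ref{CompApp}.

\begin{lem}\label{SigmaLem}
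If $\Sigma$ is minimal, then $|\Delta\sigma-6\sigma|\leq C(n)\left(|\mathbf A|^2+|\sigma|^2\right)|\sigma|$.
\end{lem}

On a tame graph, $|\mathbf A|$ and $|\sigma|$ tend to zero as $x\to0$. Hence blow-up limits of $\sigma$ are closed solutions of $\Delta\sigma=6\sigma$ on a Legendrian model.

\subsection{Unique continuation at infinity}
We begin with the limiting equation.

\begin{lem}\label{ModelSigmaLem}
Let $G$ be a Legendrian model and let $\sigma$ be a closed two-form on $S_G\cap\set{x<2}$ with $\Delta\sigma=6\sigma$.
\begin{enumerate}
\item If $\sigma$ is $x^k$ times a non-zero left-invariant form, then $k(k-m+1)=m+4$.
\item If $|\sigma|\leq Cx^\tau$ for some $\tau>\gamma$, then $\sigma=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The Weitzenb\"ock formula on $\mathbb H^m$ gives $dd^*\sigma=-(2m+2)\sigma$. Let $s_1,\ldots,s_n$ be Euclidean coordinates on $V$, and write $\sigma=dx\wedge\zeta+\eta$, where $\zeta=\sum\zeta_i\,ds_i$ and $\eta=\frac12\sum\eta_{ij}\,ds_i\wedge ds_j$. Since $\sigma$ is closed, $\partial_x\eta=d_s\zeta$. We compute
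$$
(d^*\sigma)_x=x^2\sum_j\partial_j\zeta_j,\qquad(d^*\sigma)_i=-x^{m-2}\partial_x(x^{4-m}\zeta_i)-x^2\sum_j\partial_j\eta_{ji}.
$$
The $dx\wedge ds_i$ component of the equation is therefore
\begin{equation}\label{EulerEqn}
\mathcal P(x\partial_x+2)\zeta_i=-x^2\sum_j\partial_j^2\zeta_i-2x\sum_j\partial_j\eta_{ji},
\end{equation}
where $\mathcal P(k)=k(k-m+1)-(m+4)$. The larger root of $\mathcal P$ is $\gamma$.

In (1), the coefficients of $d^*\sigma$ depend only on $x$. Hence $\eta=0$, and $\zeta$ is $x^{k-2}$ times a non-zero constant form. The claim follows from \eqref{EulerEqn}.

In (2), we have $|\zeta_i|+|\eta_{ij}|\leq Cx^{\tau-2}$, and $\tau>2$. Convolve $\sigma$ in $s$ with a Schwartz function whose Fourier transform has compact support. This preserves the hypotheses and, by Bernstein's inequality, makes the $s$-derivatives bounded operators in the supremum norm. Let $M(t)=\sup_{x\leq t}x^{2-\tau}\max_i|\zeta_i|$. Integrating $\partial_x\eta=d_s\zeta$ from $x=0$ gives $|\eta_{ij}|\leq CM(x)x^{\tau-1}$. So the right side of \eqref{EulerEqn} is at most $CM(x)x^\tau$.

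As $\zeta_i=O(x^{\tau-2})$ and $\tau>\gamma$, no homogeneous solution appears when \eqref{EulerEqn} is integrated from $x=0$. Thus $M(t)\leq Ct^2M(t)$. The convolved form therefore vanishes for small $x$, and so everywhere by analyticity. Letting the Schwartz function approximate the identity gives $\sigma=0$.
\end{proof}

\begin{prop}\label{UCProp}
Let $\Sigma$ be a tame minimal graph over a component of $\Gamma$. If $|\sigma|=O(x^\tau)$ for some $\tau>\gamma$, then $\sigma=0$ for all small $x$.
\end{prop}
\begin{proof}
We first show that $\sigma$ decays faster than every power of $x$. Let $M(t)=\sup_{x\leq t}x^{-\tau}|\sigma|$, which we may assume is positive. We claim that $M(t/2)/M(t)\to0$ as $t\to0$. If not, there are $c>0$ and points $y_j\in\Sigma$, of height $x_j\to0$, with $x_j^{-\tau}|\sigma(y_j)|\geq cM(2x_j)$. Rescale so that $y_j$ has height one, and divide $\sigma$ by $|\sigma(y_j)|$. The resulting forms are bounded by $x^\tau/c$ on $\set{x\leq2}$. By Lemma \ref{SigmaLem} and interior estimates, they subconverge in $C^1_{loc}$ to a non-zero form that contradicts Lemma \ref{ModelSigmaLem}(2). This proves the claim. Hence $\sigma$, and so also $\nabla\sigma$, is $O(x^k)$ for every $k$.

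Next we prove a Carleman estimate. By tameness, the function $b=-\log x$ on $\Sigma$ satisfies $|\nabla b|\to1$ and $\nabla^2b-(g-db^2)\to0$ as $b\to\infty$. The derivatives of $b$ and the curvature of $\Sigma$ are bounded. Let $\phi$ be a two-form with compact support in $\set{b\geq b_0}$ and let $\psi=e^{sb}\phi$. Then
$$
e^{sb}\Delta\phi=\mathcal S\psi+\mathcal A\psi,\qquad\mathcal S=\Delta+s^2|\nabla b|^2,\qquad\mathcal A=-2s\nabla_{\nabla b}-s\Delta b.
$$
With $L^2$ norms and inner products, integration by parts gives
\begin{align*}
2\langle\mathcal S\psi,\mathcal A\psi\rangle={}&4s\int\nabla^2b(\nabla\psi,\nabla\psi)+4s^3\int\nabla^2b(\nabla b,\nabla b)|\psi|^2\\
&+O\left(s\|\psi\|\|\nabla\psi\|\right).
\end{align*}
So, for $b_0$ large and $s\geq1$,
$$
2\langle\mathcal S\psi,\mathcal A\psi\rangle\geq2s\|\nabla\psi\|^2-4s\|\nabla_{\nabla b}\psi\|^2-\left(\tfrac14s^3+Cs\right)\|\psi\|^2.
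$$
The definitions of $\mathcal A$ and $\mathcal S$ give
$$
4s\|\nabla_{\nabla b}\psi\|^2\leq\tfrac2s\|\mathcal A\psi\|^2+Cs\|\psi\|^2,\qquad\|\nabla\psi\|^2\geq\tfrac12s^2\|\psi\|^2-\|\mathcal S\psi\|\|\psi\|.
$$
Combining these, for all large $s$,
$$
\|e^{sb}\Delta\phi\|^2\geq\left(\tfrac34s^3-s^2-Cs\right)\|\psi\|^2\geq\tfrac12s^3\|e^{sb}\phi\|^2.
$$

Let $\chi$ be a cutoff that vanishes for $b\leq b_0$ and equals one for $b\geq b_0+1$. By the rapid decay of $\sigma$, the estimate extends to $\phi=\chi\sigma$. Since $|\Delta\sigma|\leq C|\sigma|$, we obtain
$$
\tfrac12s^3\|e^{sb}\chi\sigma\|^2\leq C\|e^{sb}\chi\sigma\|^2+Ce^{2s(b_0+1)}.
$$
Letting $s\to\infty$ shows that $\sigma=0$ on $\set{b>b_0+1}$.
\end{proof}

\subsection{Optimal regularity}
We may now prove Theorem \ref{main2}.

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{TameLem}, outside a compact set $\Sigma$ is a tame graph $F_w$ over $\Gamma$. The proof of Theorem \ref{main1} shows that it is of class $C^{m+1,\alpha}$ for all $\alpha<\alpha_m$. As $m\geq3$, we have $m<\gamma<m+1$, and $\gamma$ is the only indicial root in $[0,m+1)$. So when $\mu+\eps<m+1$, any limit in Lemma \ref{ImproveLem}(2) has the form
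\begin{equation}\label{LimitEqn}
v_\infty=x^\gamma e_{ia},\qquad a\in V_p\setminus\set0.
\end{equation}

We first claim that
\begin{equation}\label{FormalLagEqn}
\sigma(\hat w)=O(x^{m+1}).
\end{equation}
The left side is smooth up to $x=0$ and vanishes there. Suppose its leading term is $x^k\sigma_k$, with $1\leq k\leq m$ and $\sigma_k(p)\neq0$. By \eqref{DerivEqn} and \eqref{DecayEqn}, $\sigma(w)-\sigma(\hat w)$ and its $D$-derivatives are $o(x^m)$. So the rescalings of $t^{-k}\sigma(w)$ at $(t,p)$ converge smoothly, as $t\to0$, to the form with components $x^k\sigma_k(p)$. Lemmas \ref{SigmaLem} and \ref{ModelSigmaLem}(1) give $k(k-m+1)=m+4$. This is false for $1\leq k\leq m$, which proves \eqref{FormalLagEqn}.

\emph{(1) implies (2).} Suppose that the second alternative of Lemma \ref{ImproveLem} occurs with $\mu+\eps<m+1$. Since $\sigma(w)=0$, \eqref{FormalLagEqn} shows that $c_j^{-1}(\sigma(w)-\sigma(\hat w))$ tends to zero after rescaling. Hence $v_\infty$ is in the kernel of the linearization of $\sigma$; that is, $\omega(v_\infty,\cdot)$ is a closed one-form on $S_{G_p}$. By \eqref{LimitEqn} this form is $-x^{\gamma-1}\langle a,dz\rangle$, which is not closed. So the first alternative always holds, and $v=O(x^\mu)$ for all $\mu<m+1$. As in the proof of Theorem \ref{main1}, this gives (2).

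That (2) implies (3) is clear.

\emph{(3) implies (1).} We may take $\alpha<1$. The function $\xi-\hat\xi$ is of class $C^{m+1,\alpha}$, and it is $o(x^{m+1})$ by \eqref{DecayEqn}. By Taylor's theorem it is $O(x^{m+1+\alpha})$. Hence the $\mathbb C^n$-component of $v$ satisfies $v'=O(x^{m+\alpha})$. Apply Lemma \ref{ImproveLem} with
$$
\mu<\gamma<\tau=\mu+\eps\leq m+\alpha.
$$
In the second alternative we would have $v_\infty'=0$, contradicting \eqref{LimitEqn}. Therefore $v=O(x^\tau)$, and $\sigma(w)=O(x^\tau)$ by \eqref{DerivEqn} and \eqref{FormalLagEqn}. Proposition \ref{UCProp} shows that $\Sigma$ is Lagrangian outside a compact set.

As $\Sigma$ is real analytic, it remains to see that each component $\Sigma_0$ of $\Sigma$ is unbounded. For a proper minimal submanifold this follows from (M2). For a minimizer $T$, the singular set has dimension at most $m-2$ by Almgren's theorem \cite{Almgren,DS}. So $T\llcorner\Sigma_0$ is a cycle, by \cite[4.1.20]{Federer}. If it were bounded, removing it would decrease the mass.

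\emph{Optimality.} Fix a vertical model $G$ of dimension $n$. Choose smooth maps $\mathbb S^n\to N$ such that the $j$th maps a disk diffeomorphically onto $G\cap\set{\|q\|\leq j}$, and maps the rest of the sphere into $\set{\|q\|\geq j}$. The bundle $T\mathbb S^n\otimes\mathbb C$ is trivial. So, by the $C^0$-dense $h$-principle \cite[Section 16.1]{EM}, every map $\mathbb S^n\to N$ is a uniform limit of Legendrian immersions. A generic Legendrian immersion is an embedding. We thus obtain Legendrian spheres $\Gamma_j$ with $\Gamma_j\to G$.

By Proposition \ref{ConvProp}(2), any area-minimizing currents $T_j$ spanning $\Gamma_j$ converge smoothly on compact sets to $S_G$. But $S_G$ is tangent to both $e_*$ and $Je_*=e_0$. Hence, for large $j$, no such $T_j$ is Lagrangian.
\end{proof}

\subsection{Legendrians of small $CR$-volume}
We allow $m=2$ in this subsection.

\begin{proof}[Proof of Theorem \ref{main3}]
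Let $T$ be an area-minimizing current that spans $\Gamma$. As $\Div_PY_{\mathcal V}\geq1$, the ratio $\|T\|(B_r(y))/\mathcal V(r)$ is non-decreasing in $r$. We compute its limit, and after applying an isometry $I_{t,q}$ we may take $y=o$. By \eqref{CayleyEqn}, $\cosh\rho=|1+W|/(2x)$. By tameness, the volume element of $T$ near infinity is $(1+o(1))x^{-m}\,dx\,dV_\Gamma$. Hence
\begin{equation}\label{DensityEqn}
\lim_{r\to\infty}\frac{\|T\|(B_r(o))}{\mathcal V(r)}=\int_\Gamma\left(\frac2{|1+W|}\right)^{m-1}dV_\Gamma.
\end{equation}
The Cayley transform scales horizontal vectors by $2/|1+W|$, so the right side is the volume of the image of $\Gamma$ in $\mathbb S^{2n+1}$ -- cf. \cite[Lemma 4.2]{BB}. It follows that
\begin{equation}\label{RatioEqn}
\|T\|(B_r(y))\leq(1+\eps)|\mathbb S^{m-1}|\,\mathcal V(r)\quad\text{for all }y\in X,\ r>0.
\end{equation}
For $\eps$ small, Allard's theorem shows that $T$ is a smooth embedded submanifold $\Sigma$ with multiplicity one and uniform local estimates.

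We claim that $\sup_\Sigma(|\mathbf A|+|\sigma|)$ tends to zero with $\eps$, uniformly in $\Gamma$. Take $\eps_j\to0$ and points $y_j\in\Sigma_j$, and move $y_j$ to $o$. A subsequence converges smoothly to a minimal submanifold through $o$. By \eqref{RatioEqn} and monotonicity, its volume ratio about $o$ is constant. So $\Div_PY_{\mathcal V}=1$ on its tangent planes, which means that $\nabla\rho$ is tangent to the limit and $J\nabla\rho$ is normal to it. The limit is therefore the exponential image of a Lagrangian plane at $o$. Hence $|\mathbf A|(y_j)+|\sigma|(y_j)\to0$, which proves the claim.

For $\eps$ small, Lemma \ref{SigmaLem} now gives $\Delta|\sigma|^2\geq|\sigma|^2$ on $\Sigma$. As $\sigma\to0$ at infinity, the maximum principle shows that $\Sigma$ is Lagrangian. We may also assume $|\mathbf A|\leq\frac12$. Since $\Gamma$ is connected and $\Sigma$ has no compact components, $\Sigma$ is connected. The proper function $\cosh\rho$ satisfies
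$$
\nabla_\Sigma^2\cosh\rho\geq(\cosh\rho-|\mathbf A|\sinh\rho)g>0,
$$
so $\Sigma$ is diffeomorphic to $\Real^m$.

Finally, Bronstein \cite[Theorem 4.2]{Bronstein} proves the following for a Hadamard manifold whose curvature is pinched between $-C$ and $-1$: a connected proper minimal submanifold with $\sup|\mathbf A|<1$ is the only complete minimal submanifold of its dimension with its ideal boundary. This gives the uniqueness.
\end{proof}

\begin{rem}\label{OpenRem}
The hypothesis of Theorem \ref{main3} holds for all Legendrians that are $C^\infty$-close to a totally geodesic one, and these are parameterized by functions on $\mathbb S^n$. Indeed, $\lambda_{CR}[\Gamma]$ is the supremum over $(t,q)\in X$ of the integral in \eqref{DensityEqn}, taken over $\delta_{1/t}(q^{-1}\Gamma)$. Let $\Gamma_j$ converge smoothly to a totally geodesic Legendrian sphere and let $(t_j,q_j)$ be arbitrary. By \eqref{TaylorEqn} and dominated convergence, a subsequence of the integrals tends either to zero or to the volume of a $CR$-image of that sphere, which is at most $|\mathbb S^n|$.
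\end{rem}

\appendix
\section{Geometric computations}\label{CompApp}

\subsection{Distance to a model}
\begin{proof}[Proof of Lemma \ref{BarrierLem}]
Let $\varrho=\dist(\cdot,S)$. In the horizontal case $S$ is totally geodesic and the curvature is at most $-1$. So $\nabla^2\varrho\geq\tanh\varrho\,(g-d\varrho^2)$, and therefore $\nabla^2f_G\geq2f_Gg$.

In the vertical case, $(x,z,u)\mapsto(x,z)$ is a Riemannian submersion onto $\mathbb H^{2n+1}$, and $S$ is the preimage of a totally geodesic $\mathbb H^{m-1}$. Hence $f_G=|z^\perp|^2/x^2$, where $z^\perp$ is the component of $z$ in $V^\perp$. Write $s=\sinh\varrho$ and suppose $s>0$. By \eqref{ConnEqn}, on $e_*^\perp$ the form $\frac12\nabla^2f_G$ agrees with the corresponding form on $\mathbb H^{2n+1}$. It therefore has eigenvalue $s^2$ on a subspace of dimension $m-1$, and eigenvalues at least $1+s^2$ on its complement. The remaining entries are
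$$
\tfrac12\nabla^2f_G(e_*,e_*)=2s^2,\qquad\nabla^2f_G(e_0,e_*)=0,\qquad\tfrac12\nabla^2f_G(e_a,e_*)=-\frac{\langle ia,z^\perp\rangle}x.
$$
Let $Q$ be the $m$-plane spanned by $e_*$ and that subspace. There is then a unit vector $e\perp e_*$ such that
$$
\tfrac12\Delta_Pf_G\geq ms^2+\operatorname{tr}(P(1-Q))+2s\,g(Pe_*,e).
$$
Let $t=|(1-P)e_*|$. As $P$ and $Q$ have the same dimension, $\operatorname{tr}(P(1-Q))=\operatorname{tr}((1-P)Q)\geq t^2$. As $e\perp e_*$, we have $|g(Pe_*,e)|\leq t$. Hence
$$
\tfrac12\Delta_Pf_G\geq ms^2+t^2-2st\geq(m-1)s^2\geq f_G.\qedhere
$$
\end{proof}

\subsection{The Jacobi operator of a model}
\begin{proof}[Proof of Lemma \ref{JacobiLem}]
In the horizontal case, $L=\Delta^\perp-(m+3)$ on $J(TS)=iV\oplus\Real e_*$, and $L=\Delta^\perp-m$ on its complement in the normal bundle. The first claim follows from Kato's inequality. For $a,a'\in V$, \eqref{ConnEqn} gives
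$$
\nabla_{e_a}^\perp e_{ia'}=-\langle a,a'\rangle e_*,\qquad\nabla_{e_a}^\perp e_*=e_{ia},
$$
and shows that constant sections of $(V+iV)^\perp$ are parallel. So on constant sections $\Delta^\perp$ acts by $0$, $-1$ and $-(m-1)$ on $(V+iV)^\perp$, $iV$ and $\Real e_*$. This gives the stated values of $E$.

In the vertical case, apply \eqref{CoframeEqn} to the graph over $S$ of $v:S\to V^\perp$. To second order in $v$, its volume element is
$$
1+\omega_0(v,e_*v)+\tfrac12|dv+ve^0|^2.
$$
Since $\Div_Se_0=-m$ and $\Div_Se_*=0$, the second variation of area is
$$
\int_S|dv|^2+(m+1)|v|^2+2\omega_0(v,e_*v).
$$
Hence $Lv=\Delta_Sv-(m+1)v+2B(e_*v)$, where $\Delta_S$ acts on components and $B$ is multiplication by $i$ followed by projection to $V^\perp$. In particular, $E=m+1$. The map $B$ is skew and has norm at most one. So, if $Lv=0$, then
$$
\tfrac12\Delta_S|v|^2=|dv|^2+(m+1)|v|^2+2\langle e_*v,Bv\rangle\geq|d|v||^2+m|v|^2.
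$$
Here we used $Bv\perp v$ to absorb the last term with the part of $dv$ that is orthogonal to $v$. This is the first claim.
\end{proof}

\subsection{The K\"ahler form of a minimal submanifold}
\begin{proof}[Proof of Lemma \ref{SigmaLem}]
Let $E_i$ be an orthonormal frame of $\Sigma$. For tangent $Y$, let $BY=(JY)^\top$, so that $\sigma(Y,Z)=g(BY,Z)$. Let $\mathcal QY=\sum_{i,j}g(\mathbf A(E_i,Y),\mathbf A(E_i,E_j))E_j$. As $\omega$ is parallel, differentiating $\sigma$ twice gives
\begin{align*}
\Delta\sigma(Y,Z)={}&\omega(\Div\mathbf A(Y),Z)+\omega(Y,\Div\mathbf A(Z))\\
&+2\sum_i\omega(\mathbf A(E_i,Y),\mathbf A(E_i,Z))-\sigma(\mathcal QY,Z)-\sigma(Y,\mathcal QZ).
\end{align*}
By minimality, the Codazzi equation and the formula for the curvature of $X$,
$$
\Div\mathbf A(Y)=\sum_i(R(E_i,Y)E_i)^\perp=-3(JBY-B^2Y).
$$
So the first two terms add up to $6\sigma(Y,Z)+6g(B^3Y,Z)$. Since $J$ is orthogonal and $\Sigma$ is half-dimensional, the restrictions of $\omega$ to the tangent and normal spaces have the same norm. The remaining terms are therefore bounded by $C|\mathbf A|^2|\sigma|$.
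\end{proof}

\end{document}
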